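\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}
\usepackage[shortlabels]{enumitem}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Prob}{Prob}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\cD}{\mathcal{D}_\nu}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Stable hypersurfaces in round spheres]
{Stable Constant Mean Curvature Hypersurfaces in Round Spheres of Large Dimension}
\author{Claude}
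\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there are absolute constants $n_0$ and $H_0$ such that, for all
$n\geq n_0$ and all $H\geq H_0n$, the unit sphere $S^{n+1}$ contains a
complete, two-sided, strongly stable immersed hypersurface of constant mean
curvature $H$. Thus the nonexistence theorems for complete stable
hypersurfaces of constant mean curvature in positively curved manifolds fail
in large dimension, even for the round metric. In hyperbolic space of large
dimension, every value of the mean curvature is attained by a complete
strongly stable hypersurface. The proof combines a smoothing of unions of mean
convex domains, a random covering, and forced mean curvature flow.
\end{abstract}

\maketitle

\section{Introduction}

Let $M^n\to X^{n+1}$ be a complete, connected, two-sided immersion with unit
normal $\nu$, second fundamental form $A$, and constant mean curvature
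$H=\tr A$. Write $q=|A|^2+\overline{\Ric}(\nu,\nu)$. The immersion is
\emph{strongly stable} if
\begin{equation}\label{eq:stable}
\int_M q\phi^2\leq\int_M|\nabla\phi|^2
\qquad\text{for all }\phi\in C_c^\infty(M).
\end{equation}
When $H=0$ this is the usual stability of a minimal hypersurface. As Simons
\cite{Simons} observed, the test function $1$ excludes closed examples if $X$
has positive Ricci curvature. A basic problem is to decide how far this
obstruction extends to complete hypersurfaces.

Positive Ricci curvature does not suffice, by an example of
Chodosh--Li--Stryker \cite{CLS}. Under nonnegative sectional curvature, on the
other hand, there are strong theorems in low dimension. Chodosh--Li--Stryker
\cite{CLS} showed that a stable minimal hypersurface has $q\equiv0$ if $X^4$
also has uniformly positive scalar curvature and weakly bounded geometry.
Hong--Wang \cite{HW} removed the last hypothesis.
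Catino--Mastrolia--Roncoroni \cite{CMR} excluded stable minimal hypersurfaces
in closed positively curved manifolds for $n\leq5$.

For constant mean curvature the problem goes back to do Carmo \cite{dC}. The
case $n=2$ is due to da Silveira \cite{Sil}. The cases $n=3,4$ were treated by
Cheng \cite{Cheng} and Elbert--Nelli--Rosenberg \cite{ENR}, and $n=5$ by
Chen--Hong--Li \cite{CHL} and Miranda \cite{Mir}. Using the stable Bernstein
theorem of Hong--Li--Wang \cite{HLW}, Z.~Wang \cite{Wang} proved that for
$n\leq6$ the round sphere contains no complete strongly stable hypersurface,
whatever the value of $H$. In arbitrary dimension the available results
require more, such as subexponential volume growth \cite{INS} or, in Euclidean
space, proper embeddedness \cite{Niu}.

We show that a restriction on the dimension is necessary.

\begin{theorem}\label{thm:sphere}
There are absolute constants $n_0$ and $H_0$ with the following property. For
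every $n\geq n_0$ and every $H\geq H_0n$ there is a complete, connected,
noncompact, two-sided immersion $M^n\to S^{n+1}(1)$ of constant mean curvature
$H$, with bounded second fundamental form, such that
\begin{equation}\label{eq:gap}
\int_M\bigl(|\nabla\phi|^2-q\phi^2\bigr)\geq\frac{H^2}{n}\int_M\phi^2
\qquad\text{for all }\phi\in C_c^\infty(M).
\end{equation}
\end{theorem}

In particular, the theorem of Barbosa--do Carmo--Eschenburg \cite{BCE}, that
closed volume-preserving stable hypersurfaces of $S^{n+1}$ are geodesic
spheres, does not extend to complete hypersurfaces. There is also no intrinsic
radius estimate for strongly stable hypersurfaces in these spheres.

The threshold $H_0$ for the averaged mean curvature is independent of $n$.
This uniformity gives a complete answer in hyperbolic space. There,
Gaia--Mazzeo--Miranda \cite{GMM} constructed strongly stable examples with $H$
near $n$, and Z.~Wang \cite{Wang} noted that certain tubes are strongly
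stable. In \cite{GMM} it is asked for the least number $H_*$, depending on
$n$, above which there are no complete strongly stable immersions. Such a
number exists for $n\leq6$ \cite{Wang}. For large $n$ it does not.

\begin{theorem}\label{thm:hyperbolic}
There is $n_0$ such that, for every $n\geq n_0$ and every $H\geq0$, the
hyperbolic space $\mathbb H^{n+1}(-1)$ contains a complete, noncompact,
two-sided, strongly stable immersed hypersurface of constant mean curvature
$H$.
\end{theorem}

Both results follow from one construction, Theorem~\ref{thm:general}, which
works for ambient curvature of either sign. It includes curvature zero, the
setting of do Carmo's original question. The examples are only immersed, and we
do not compute $n_0$ or $H_0$. The method needs $H\neq0$, and it does not
settle the case of minimal hypersurfaces in spheres of large dimension.

We now describe the proof. Let $d=n+1$ and let $k$ be a small fixed fraction
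of $d$. On the unit tube around a totally geodesic $k$-dimensional disc of
radius $15$ we have $q\approx d$, while the first Dirichlet eigenvalue is of
order $k^2$. So this piece is very stable. We arrange such pieces along a
tree. Exponentially many new discs are centered near the rim of each disc and
perpendicular to it, and the hypersurface stays near the boundary of the union
of all the tubes. Stability comes from the growth of area along the tree, in
the spirit of the nonamenable coverings in \cite{CLS,GMM}.

There are three ingredients. First, in large dimension a union of domains with
$H>\Lambda\approx d$ can be rounded off, at scale $(\log d)/d$, to a domain with
$H>\Lambda$, provided that only polynomially many of them meet at each exposed
point. The rounding is a Hopf--Cole superposition. A related device gives
barriers for travelling graphs in Monneau--Roquejoffre--Roussier-Michon
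\cite{MRR}. Second, a random choice of the new discs, in the manner of Rogers
\cite{Rogers}, covers the rim of the old tube and has polynomial multiplicity
just outside it. This produces an inner and an outer barrier. We build the tree
from the leaves to the root and adapt the number of new discs to the exact
solution already found, so errors do not accumulate. Third, forced mean
curvature flow between the barriers converges smoothly. It is controlled by
maximum principles of Ecker--Huisken type \cite{EH}, which also give the
stability.

The paper is organized as follows. Section~\ref{sec:model} contains the model
computations. Section~\ref{sec:flow} states the inductive hypothesis and
studies the flow. Section~\ref{sec:core} proves a curvature estimate, and
Section~\ref{sec:cover} constructs the covering. The inductive step is carried
out in Section~\ref{sec:step}, and the theorems are proved in
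Section~\ref{sec:proof}.

\section{Model tubes and hypersurface identities}\label{sec:model}

Let $\MM$ be the simply connected space form of dimension $d=n+1$ and
curvature $\kappa$, where $|\kappa|\leq\kappa_0$. We write $D,\bar\Delta$ for
the ambient connection and Laplacian, and $\nabla,\Delta$ for those of a
hypersurface. The normal $\nu$ of a boundary points outward, and $A=D\nu$. The
norm of a tensor as a multilinear map is $\|\cdot\|$, while $|A|$ is the
Hilbert--Schmidt norm.

We fix, in this order, a small number $\sigma$, a large number $\alpha$, and a
small number $\kappa_0$. Then we take $d$ large and put
\[
k=\lfloor d/\alpha\rfloor,\quad m=d-k-1,\quad L=15,\quad
\delta=d^{-4/5},\quad \eta=d^{-9/10}.
\]
The letters $c,C$ denote positive constants independent of all parameters, and
$C_*$ may depend on $\sigma$ and $\alpha$. The symbol $o(1)$ refers to
$d\to\infty$. It is uniform in $\kappa$ and in the step of the induction.

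Fix a totally geodesic $k$-dimensional subspace $P\subset\MM$ and a point
$o\in P$. Let $(x,y)\in\R^k\times\R^{d-k}$ be Fermi coordinates along $P$
centered at $o$, and put $r=|x|$, $\rho=|y|$. The group
$G=O(k)\times O(d-k)$ acts by isometries, and $\rho$ is the distance to $P$.
Let $\sn$ solve $\sn''=-\kappa\sn$, $\sn(0)=0$, $\sn'(0)=1$, and let
$\cs=\sn'$. Then
\[
\bar\Delta\rho=\lambda(\rho):=m\frac{\sn'}{\sn}(\rho)+k\frac{\cs'}{\cs}(\rho).
\]
Our mean curvature will be $\Lambda:=\lambda(1)=m+O(|\kappa|d)$. We have
\begin{equation}\label{eq:lambda}
0.9d\leq\Lambda\leq1.1d,\qquad -2d\leq\lambda'\leq-d/2\quad\text{on }[0.9,1.1].
\end{equation}

A \emph{placement} is an isometry $g$ of $\MM$ such that $p_g=g(o)$ lies on the
sphere $\{r=L-\sigma\}\subset P$ and $g(P)$ is perpendicular to $P$ at $p_g$.
Let $\pi_g$ be the orthogonal projection of $\R^{d-k}$ onto the tangent space of
$g(P)$ at $p_g$. Put $r_g=r\circ g^{-1}$ and $\rho_g=\rho\circ g^{-1}$. Let
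$\varrho$ be the distance to the disc $P_L=P\cap\{r\leq L\}$. When $\kappa=0$,
\begin{equation}\label{eq:euclid}
\begin{gathered}
r_g=|\pi_gy|,\qquad \rho_g=|Y_g|,\qquad Y_g=(x-p_g,\,y-\pi_gy),\\
\varrho=|Y_0|,\qquad Y_0=\bigl((r-L)_+\,x/r,\,y\bigr).
\end{gathered}
\end{equation}

On $\{r,\rho\leq40\}$, the metric and the placements differ from their
Euclidean counterparts by $O(|\kappa|)$, together with three derivatives
measured in $\|\cdot\|$. The implied constants are independent of $d$, since
each such estimate involves only a bounded number of vectors. The same holds
for $\varrho$ and $D\varrho$ on $\{\varrho\geq1/2\}$. Consequently, an inequality
between lengths, angles, or Laplacians divided by $d$ persists for
$|\kappa|\leq\kappa_0$ if it holds for $\kappa=0$ with a margin independent of
$d$. \emph{We verify inequalities of this kind using \eqref{eq:euclid}.} All
estimates at the scales $\delta$ and $\eta$ are made in $\MM$ itself.

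For a function $f$ and a unit vector $\nu$, define
\[
\cD f=\bar\Delta f-D^2f(\nu,\nu)-\Lambda\ip{\nu}{Df}.
\]
On a regular level set of $f$, with $\nu=Df/|Df|$, we have
$\cD f=|Df|(H-\Lambda)$. If $|Ds|\equiv1$ and $\|D^2s\|\leq\Lambda/6$, then
\begin{equation}\label{eq:distance}
\cD s\geq\bar\Delta s-\Lambda+\frac\Lambda3|\nu-Ds|^2,
\end{equation}
because $D^2s(Ds,\cdot)=0$ and $1-\ip\nu{Ds}=\frac12|\nu-Ds|^2$.

\begin{lemma}\label{lem:softmin}
Let $\beta=\Lambda/12$. Suppose that finitely many functions $s_i$, $i\in I$,
satisfy $\cD s_i\geq a_i+\frac\Lambda3|\nu-Ds_i|^2$ at a point. Put
\[
F_I=-\beta^{-1}\log\sum_{i\in I}e^{-\beta s_i},\qquad
\mu_i=e^{-\beta(s_i-F_I)}.
\]
Then $\sum\mu_i=1$, $DF_I=\sum\mu_iDs_i$, and
\begin{gather*}
F_I\leq\min s_i\leq\sum\mu_is_i\leq F_I+\beta^{-1}\log|I|,\\
\cD F_I\geq\sum\mu_ia_i+\frac\Lambda4|\nu-DF_I|^2.
\end{gather*}
\end{lemma}

\begin{proof}
The first line follows from $-\sum\mu_i\log\mu_i\leq\log|I|$. Next,
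\[
D^2F_I=\sum\mu_iD^2s_i-\beta\sum\mu_i(Ds_i-DF_I)^{\otimes2}.
\]
The trace of the last sum over $\nu^\perp$ is at most
$\sum\mu_i|Ds_i-\nu|^2$. Since $\Lambda/3-\beta=\Lambda/4$, Jensen's inequality
finishes the proof.
\end{proof}

The function $\varrho$ is $C^{1,1}$ on $\{0.9\leq\varrho\leq1.1\}$, with
$\|D^2\varrho\|\leq C$. Since $P_L$ is convex in $P$, Riccati comparison along
normal geodesics gives $\bar\Delta\varrho\geq\lambda(\varrho)$ almost everywhere.
Mollify $\varrho-1+\delta$ near $\{r=L\}$ at a very small scale. We obtain a
smooth function $s_0$, within $d^{-10}$ of $\varrho-1+\delta$ in $C^1$ and equal
to it for $r\leq14$. By \eqref{eq:lambda} and \eqref{eq:distance}, and since
$d\delta/4-2\geq\eta\Lambda$,
\begin{equation}\label{eq:s0}
\cD s_0\geq\eta\Lambda+\frac\Lambda3|\nu-Ds_0|^2
\qquad\text{where }\varrho\geq0.9\text{ and }s_0\leq\delta/2.
\end{equation}

The following function will measure progress along the tree.

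\begin{lemma}\label{lem:Phi}
Let $\Phi_\circ=800\alpha^2\rho^2+4\alpha r^2$, and let $t$ be either $\varrho$
or $\rho_g$ for a placement $g$. At points where $r\leq17$, $\rho\leq20$ and
$0.9\leq t\leq1+d^{-1/2}$,
\[
\bar\Delta\Phi_\circ-\Lambda\ip{Dt}{D\Phi_\circ}\geq2d.
\]
\end{lemma}

\begin{proof}
Take $\kappa=0$ and write $Dt=(e',e'')\in\R^k\times\R^{d-k}$. In both cases
\eqref{eq:euclid} gives $\ip{e''}y=t|e''|^2=t(1-|e'|^2)$. Hence
\[
\ip{Dt}{D\Phi_\circ}\leq1600\alpha^2(1-|e'|^2)+136\alpha|e'|+o(1)
\leq1600\alpha^2+2.9.
\]
Since $\bar\Delta\Phi_\circ=1600\alpha^2(m+1)+8\alpha k$, the left side in the
lemma is at least $5d$. This leaves the required margin.
\end{proof}

Finally, let hypersurfaces move with normal velocity $v=\tilde h-H$, where
$\tilde h$ is an ambient function. For an ambient function $f$ and an ambient
vector field $Z$, the standard variation formulas and the Codazzi equation give
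\begin{align}
(\Delta-\partial_t)f&=\cD f-(\tilde h-\Lambda)D_\nu f,\label{eq:evf}\\
(\partial_t-\Delta)\ip Z\nu&=|A|^2\ip Z\nu-2\ip A{DZ}
-\ip{\tr_{\nu^\perp}D^2Z}\nu\label{eq:evZ}\\
&\qquad+\tilde h\ip{D_\nu Z}\nu-\ip Z{\nabla\tilde h},\notag\\
\mathcal Lv&=0,\qquad \mathcal L:=\partial_t-\Delta-q-D_\nu\tilde h.\label{eq:evv}
\end{align}
Here $q=|A|^2+n\kappa$.

\section{Stages and the forced flow}\label{sec:flow}

The \emph{core} is the set $\cC=\{r<12,\ \rho<2\}$. The definitions below
involve constants $C_0,C_1,C_3$, to be fixed in Section~\ref{sec:step}. The
constant $C_0\geq200$ is absolute, and $C_1,C_3$ depend on $\alpha$. We set
\begin{gather*}
C_2=7C_0^2,\qquad K_0=C_2C_0^2,\qquad \sigma=1/(7K_0),\\
K_1=C_2+5,\qquad K_2=2K_1^2C_1^2,\qquad K_3=K_1C_1.
\end{gather*}

A \emph{background} consists of the following data. First, $N$ is a manifold of
dimension $d$ and constant curvature $\kappa$, not necessarily complete. It
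contains a distinguished copy of $\cC$, and $\cC\cap\{r\leq t\}$ is closed in
$N$ for every $t<12$. Second, $h$ and $\chi$ are smooth functions on $N$ with
$0\leq\chi\leq1$, $\chi=0$ on $\cC$, and $h=\Lambda$ outside $\supp\chi$. Third,
$W\subset N$ is open and carries smooth functions $f,\Phi$ and a vector field
$Z$. For every unit vector $\nu$ at a point of $W$ we require:
\begin{enumerate}[label=\textup{(A\arabic*)}]
\item $|f|\leq1/K_0$, $|Df|\leq2$, and $\cD f\geq\frac d5|\nu-Df|^2-\sqrt d$;
\item $|Z|,\|DZ\|,\|D^2Z\|\leq C_0$ and $\ip Z{Df}\geq8$;
\item $\Phi\geq0$, $|D\Phi|\leq C_1$, and
$\cD\Phi\geq d\,(1-C_1|\nu-Df|-C_1\chi)$;
\item $|h-\Lambda|+|Dh+K_3d\chi Z|\leq\sqrt d$ and $\|D^2h\|\leq d^2$;
\item on $W\cap\cC$, $f=\rho-1+\delta$, $Z=200\rho D\rho$, and $\Phi=\Phi_\circ$.
\end{enumerate}
A \emph{stage} is a background together with a compact domain $E\subset N$ whose
smooth boundary $M\subset W$ satisfies $H=h$ and:
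\begin{enumerate}[label=\textup{(B\arabic*)}]
\item $\ip Z\nu-K_0f\geq3$ on $M$;
\item for $z\in M$, the closed ball of radius $\frac\delta{20}e^{-\Phi(z)}$
about $z$ is a compact subset of $W$;
\item $\cC\cap\{\rho\leq1-C_3\delta\}\subset E\cap\cC\subset\{\rho\leq1\}$.
\end{enumerate}
The \emph{depth} of a stage is the distance from $\cC$ to $\supp\chi$. The
function $\chi$ marks the last generation of the tree. There the equation is
modified so that $M$ can be closed, and these pieces disappear in the limit.

Fix a cutoff $\chi_0(r)$ on $\cC$, equal to $1$ for $r\leq11$ and to $0$ for
$r\geq11.5$. Put $h^+=h+\eta\Lambda\chi_0$.

\begin{proposition}\label{prop:flow}
In a background, let $\tilde h$ be $h$ or $h^+$. Let $M_t=\partial E_t$ be the
flow with outward velocity $v=\tilde h-H$, starting from a compact smooth domain
whose boundary lies in $W$ and satisfies \textup{(B1)}. While $M_t\subset W$,
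condition \textup{(B1)} persists, and the positive function
\[
\psi=(\ip Z\nu-1)e^{-\Psi},\qquad \Psi=K_1\Phi+K_2f,
\]
satisfies
\begin{equation}\label{eq:psi}
\mathcal L\psi\geq2d\,\psi.
\end{equation}
If the flow stays in a compact subset of $W$, it exists for all time and
converges smoothly to the boundary of a domain. This boundary has $H=\tilde h$
and $|A|\leq C(d)$, where $C(d)$ is independent of the background.
\end{proposition}

\begin{proof}
By (A4), $-\ip Z{\nabla\tilde h}\geq-2C_0\sqrt d$. By (A2),
$2|\ip A{DZ}|\leq\frac14|A|^2+4C_0^2d$. Thus \eqref{eq:evZ} gives
\begin{equation}\label{eq:Znu}
(\partial_t-\Delta)\ip Z\nu\geq\Bigl(\ip Z\nu-\frac14\Bigr)|A|^2-C_2d.
\end{equation}
Let $u=\ip Z\nu-K_0f$. Where $2.5\leq u\leq3$ we have $1.5\leq\ip Z\nu\leq4$,
and so $|\nu-Df|\geq4/C_0$ by (A2). At such points (A1), \eqref{eq:evf} and
\eqref{eq:Znu} give
\[
(\partial_t-\Delta)u\geq-C_2d+\frac{16K_0}{5C_0^2}d-o(d)>0.
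\]
Hence (B1) persists, and $a:=\ip Z\nu-1$ lies in $[1,C_0]$.

Since $|\nabla a|\leq C_0(|A|+1)$ and $|D\Psi|\leq C_*$, we obtain from
\eqref{eq:evf} and \eqref{eq:Znu} that
\begin{align*}
e^\Psi\mathcal L\psi
&\geq\tfrac34|A|^2-C_2d-C_*(|A|+1)
+a\bigl(\cD\Psi-D_\nu\tilde h-n\kappa-o(d)\bigr)\\
&\geq a\bigl(\cD\Psi-D_\nu\tilde h-(C_2+1)d\bigr).
\end{align*}
By (A1), (A3) and the choice of $K_2$,
\[
\cD\Psi\geq(K_1-1)d-K_1C_1d\chi-o(d).
\]
By (A4) and $\ip Z\nu\geq2$, we have $-D_\nu\tilde h\geq2K_3d\chi-o(d)$. These
inequalities prove \eqref{eq:psi}. By \eqref{eq:evv} and the maximum principle,
a sign of $v$ is preserved, and
\begin{equation}\label{eq:speed}
|v|\leq e^{-2dt}\,\psi\,\sup_{M_0}|v|/\psi.
\end{equation}

The evolution equation of $A$ gives
$(\partial_t-\Delta)|A|\leq|A|^3+C(d)(|A|^2+1)$ where $A\neq0$. At a spatial
maximum of $|A|/a$ with $|A|\geq1$, \eqref{eq:Znu} then gives
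\[
\partial_t\log\frac{|A|}a\leq-\frac{3|A|^2}{4C_0}+C(d)(|A|+1).
\]
So $|A|$ stays bounded, and $|A|\leq C(d)$ on a stationary solution. In a flow
box of $Z$ contained in $W$, each integral curve can cross $M_t$ only outward,
and hence only once. Thus $M_t$ is locally a single Lipschitz graph at a uniform
scale, and it remains an embedded boundary. The usual higher derivative
estimates give existence for all time, and \eqref{eq:speed} gives convergence.
\end{proof}

\begin{corollary}\label{cor:plus}
For every stage there is a compact domain $E^+\supset E$ whose boundary
$M^+\subset W$ satisfies \textup{(B1)} and $H=h^+$. Every point of
$E^+\setminus\Int E$ lies on a path from a point $z\in M$ to $M^+$ of length at
most $C_*\eta e^{-\Phi(z)}$.
\end{corollary}

\begin{proof}
Flow $M$ with $\tilde h=h^+$. Initially $v=\eta\Lambda\chi_0\geq0$, and
$\psi\geq1/C_*$ on $\cC$. Hence \eqref{eq:speed} gives
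$0\leq v\leq C_*\eta d\,e^{-2dt}e^{-\Phi}$. Along a trajectory, the function
$e^\Phi\geq1$ therefore changes by at most $C_*\eta$. So the trajectory from $z$
has length at most $C_*\eta e^{-\Phi(z)}$. Since $\eta=o(\delta)$, (B2) keeps the
flow in a compact subset of $W$.
\end{proof}

\section{The curvature estimate in the core}\label{sec:core}

Fix a stage. On $M^+\cap\{r\leq11\}$ we have $H=(1+\eta)\Lambda$,
$\ip{D\rho}\nu\geq1/200$, and $|\rho-1|\leq\epsilon:=2C_3\delta$. Put
$\tau=1-\ip{D\rho}\nu$.

\begin{lemma}\label{lem:core}
On $M^+\cap\{r\leq10\}$, we have $\tau\leq d^{-1/2}$ and $|A|\leq C\sqrt d$.
\end{lemma}

\begin{proof}
Let $S=D^2\rho$. Then $|S|^2\leq2d$ and $|S(\nu,\nu)|\leq4\tau$. By symmetry the
rough Laplacian of the unit field $D\rho$ is a multiple of $D\rho$, so it equals
$-|S|^2D\rho$. Formula \eqref{eq:evZ}, for a stationary hypersurface and the
field $D\rho$, becomes
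\[
\Delta\tau=(1-\tau)\bigl(|A|^2+|S|^2\bigr)-2\ip AS+HS(\nu,\nu)+O(1).
\]
Minimizing over $|A|$ gives $\Delta\tau\geq-Cd\tau-C$. Where $\tau\leq1/4$ we
also get $\Delta\tau\geq\frac12|A|^2-Cd$. Moreover,
\[
\Delta\rho=\lambda(\rho)-S(\nu,\nu)-H(1-\tau)\geq\tfrac d2\tau-C\epsilon d.
\]

Fix $z_0\in M^+$ with $r\leq10.5$, and let $\ell$ be the ambient distance to
$z_0$. With $K=\epsilon^{-1/3}$, maximize $\tau+K(\rho-1)-4^5\ell^4$ on
$M^+\cap\{\ell\leq1/4\}$. The maximum is at least $-K\epsilon$, so it is attained
at an interior point. There $\ell^4\leq b:=\tau+2K\epsilon$. Since
$\Delta\ell^4\leq Cd\ell^2$, the maximum principle gives
\[
Kb\leq CK^2\epsilon+C\sqrt b.
\]
Thus $\tau(z_0)\leq b\leq C\epsilon^{2/3}\leq\theta:=d^{-1/2}$.

Now let $r(z_0)\leq10$, put $\varphi=1-16\ell^2$, and maximize
$|A|\varphi/(2\theta-\tau)$. We may assume that at the maximum $|A|/\sqrt d$ is
so large that $\Delta\tau\geq|A|^2/4$. Simons' identity gives
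\[
\Delta|A|\geq-|A|\bigl(|A|^2+H|A|+d\bigr),
\]
and we have $|\nabla\tau|\leq C|A|$. Take the Laplacian of the logarithm at the
maximum, and use the first order condition to eliminate $\nabla|A|$. This yields
\[
\frac{|A|^2}{8\theta}\leq|A|^2+H|A|+d+\frac{C|A|}{\theta\varphi}
+\frac{Cd}{\varphi^2}.
\]
Therefore $|A|\varphi\leq C\theta d=C\sqrt d$ at the maximum, and
$|A|(z_0)\leq C\sqrt d$.
\end{proof}

Thus $M^+\cap\{r\leq10\}$ is a graph over $\{\rho=1\}$ with small slope, and it
has a tubular neighborhood of width $c/\sqrt d$. On $\{r\leq9\}$, let $s$ be the
signed distance to this graph, negative inside. Then
$|s-(\rho-1)|\leq C_*\delta$. Where $|s|\leq d^{-3/4}$, the function $s$ is smooth,
$Ds=D\rho+o(1)$, and $|D^2s|\leq C\sqrt d$. The Riccati equation and
\eqref{eq:distance} give there
\begin{equation}\label{eq:s}
\cD s\geq\eta\Lambda-Cd|s|+\frac\Lambda3|\nu-Ds|^2.
\end{equation}
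By Corollary~\ref{cor:plus}, within $\{r\leq9\}$,
\begin{equation}\label{eq:sandwich}
\{s\leq-C_*\eta\}\subset\Int E,\qquad E\subset\{s\leq0\}.
\end{equation}

\section{Covering the rim}\label{sec:cover}

For a placement $g$, put $s_g=s\circ g^{-1}$ on $\{r_g\leq9\}$ and
$s_g=+\infty$ elsewhere. For a sequence of placements $g_w$ we abbreviate
$s_{g_w}$ to $s_w$, and similarly for the other objects.

\begin{proposition}\label{prop:cover}
There are finitely many placements $g_1,g_2,\dots$ and a number
$r_*\in(L-2\sigma,L)$ such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\|\pi_w\pi_{w'}\|\leq1/10$ for $w\neq w'$;
\item for each point $(x,y)$ with $r=r_*$ and $\rho\leq1-20\delta$, some $w$
satisfies $|x-p_w|\leq\sigma$ and $s_w(x,y)\leq-\delta/2$;
\item at each point with $\varrho\geq1-4\delta$, at most $31d^2$ indices $w$
satisfy $s_w<\delta$.
\end{enumerate}
\end{proposition}

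\begin{proof}
Given $z\notin P_L$, let $\gamma$ be the unit speed geodesic from the nearest
point $z_0\in P_L$ to $z$. Write $\dot\gamma(0)=(e',e'')$. We say that $g$ is
\emph{flat at $z$} if $|\pi_ge''|\leq\sigma/2$, and \emph{steep at $z$} if
$|\pi_ge''|>0.8$. For $\kappa=0$,
\begin{equation}\label{eq:ray}
\rho_g(\gamma(t))^2=|z_0-p_g|^2+2t\ip{e'}{z_0-p_g}+t^2\bigl(1-|\pi_ge''|^2\bigr),
\end{equation}
and the middle term is nonnegative because $P_L$ is convex. If $g$ is not steep,
it follows that $\frac d{dt}\rho_g\geq1/4$ where $0.8\leq t\leq2$ and
$0.9\leq\rho_g\leq1.1$. Hence, for such $g$,
\begin{equation}\label{eq:monotone}
\frac d{dt}s_g(\gamma(t))\geq\frac15
\qquad\text{if }0.8\leq t\leq2\text{ and }|s_g|\leq d^{-3/4}.
\end{equation}

Choose $g$ at random, with $p_g$ uniform on its sphere and the differential of
$g$ uniform among the allowed linear isometries. This law is invariant under $G$,
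and $\pi_g$ projects onto a uniformly distributed $k$-plane independent of $p_g$.
For large $\alpha$, concentration on the sphere and a net argument give
\cite[Chapters~4 and~5]{Ver}
\begin{equation}\label{eq:tails}
\begin{split}
\Prob\{g\text{ is not flat at }z\}&\leq e^{-c\sigma^2d},\\
\Prob\{\|\pi_g\pi_{g'}\|>1/10\}&\leq e^{-cd},
\end{split}
\end{equation}
where $g'$ is an independent copy of $g$.

On $\Sigma=\{\varrho=1-20\delta\}$, consider the $G$-invariant function
\[
\mathsf p(z)=\Prob\{s_g(z)\leq-\delta\text{ and }g\text{ is flat at }z\}.
\]
Choose $z_*\in\Sigma$ with $\mathsf p_*:=\mathsf p(z_*)\geq\frac12\sup\mathsf p$.
We claim that $\mathsf p_*\geq\alpha^{-k}$. Take $z=(x,y)\in\Sigma$ with
$r=L-\sigma$. With probability at least $1/2$ we have
$\frac1{4\alpha}\leq|\pi_ge''|^2\leq\sigma^2/4$. Independently,
$|x-p_g|^2\leq\frac1{8\alpha}$ with probability at least $(c/\sqrt\alpha)^k$. When
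both events occur, \eqref{eq:ray} gives $\rho_g(z)^2\leq1-\frac1{10\alpha}$, so
$s_g(z)\leq-\delta$. This proves the claim for large $\alpha$.

If $g$ is flat at $z\in\Sigma$ and $s_g(z)\leq0$, then \eqref{eq:ray} gives
$|z_0-p_g|\leq0.6\sigma$. Since $\mathsf p_*>0$, the nearest point to $z_*$ lies in
the interior of $P_L$, and $r_*:=r(z_*)\in(L-2\sigma,L)$. The $G$-orbit of $z_*$ is
therefore
\[
\Sigma_*=\{r=r_*,\ \rho=1-20\delta\}.
\]

Take $\lceil d^2/\mathsf p_*\rceil$ independent placements. Increase $\alpha$ so
that $(\log\alpha)/\alpha$ is small compared with $\sigma^2$. Then the first
probability in \eqref{eq:tails} is at most $\mathsf p_*$, and the second shows that
(i) holds with probability $1-o(1)$.

Choose $\delta/2$-nets in $\Sigma$ and $\Sigma_*$ with at most $e^{Cd\log d}$ points.
At a point of the net in $\Sigma_*$, the probability that no $g_w$ is flat with
$s_w\leq-\delta$ is at most $e^{-d^2}$. At a point of the net in $\Sigma$, the number
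of $w$ with $s_w\leq-\delta$ has mean at most $4d^2$. By Chernoff's bound it exceeds
$30d^2$ with probability at most $e^{-d^2}$. So we may fix placements satisfying (i)
for which none of these events occurs.

The functions $s_w$ are $1$-Lipschitz. This gives (ii) on $\Sigma_*$, with a
placement that is not steep. The same placement works on the whole segment from
$(x,0)$ to $(x,y)$. For $t\geq0.8$ this follows from \eqref{eq:monotone}, and for
$t\leq0.8$ from \eqref{eq:ray}.

By (i),
\begin{equation}\label{eq:one}
|\pi_w\xi|^2+|\pi_{w'}\xi|^2\leq1.1|\xi|^2\qquad(\xi\in\R^{d-k},\ w\neq w').
\end{equation}
So at most one $g_w$ is steep at a given point $z$. Suppose that
$\varrho(z)\geq1-4\delta$, that $s_w(z)<\delta$, and that $g_w$ is not steep. Then
$\varrho(z)<2$ by \eqref{eq:ray}. By \eqref{eq:monotone}, $s_w\leq-2\delta$ at the
point $\gamma(1-20\delta)\in\Sigma$. Hence $s_w\leq-\delta$ at a nearest point of the
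net. There are at most $30d^2$ such $w$, which proves (iii).
\end{proof}

\section{The inductive construction}\label{sec:step}

\begin{proposition}\label{prop:step}
If there is a stage of depth at least $T$, then there is a stage of depth at least
$T+1$.
\end{proposition}

\begin{proof}
Take the placements of Proposition~\ref{prop:cover}.

\smallskip
\noindent\emph{Step 1: the new manifold.}
Let
\[
U=\{\varrho<2\}\cup\bigcup_w\{r_w<9,\ \rho_w<2\}\subset\MM.
\]
Where $5\leq r_w\leq9$ and $\rho_w\leq2$, formula \eqref{eq:euclid} and
Proposition~\ref{prop:cover}(i) give $\varrho\geq5$ and
$\rho_{w'}\geq0.9\cdot5-2$ for $w'\neq w$. So the collar
$\{5<r_w<9,\ \rho_w<2\}$ is at positive distance from all the other pieces of $U$.
Along each collar attach, by means of $g_w$, a separate copy of
$N\setminus(\cC\cap\{r\leq5\})$. The result is a manifold $N'$ of constant curvature
$\kappa$, and each $g_w$ extends to an open isometric embedding $N\to N'$.

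The sets $\{\rho_w<2\}$ miss $\cC\subset U$, and we take $\cC$ as the core of $N'$.
Transplant $h$ and $\chi$ to the copies, and set $h=\Lambda$, $\chi=0$ on $U$. A path
from the new core to $\supp\chi$ must cross the part $5<r_w<12$ of an old core. Hence
the depth increases by at least $1$.

\smallskip
\noindent\emph{Step 2: the inner barrier.}
Put $u(r)=20\delta\,e^{3\alpha(r_*^2-r^2)}$ and $C_3=20e^{3\alpha L^2}$, and define
\[
\mathcal B=\{r\leq r_*,\ \rho+u(r)\leq1\},\qquad
E^-=\mathcal B\cup\bigcup_wg_w(E).
\]
On the lateral face $\{\rho+u=1\}$ we have $|D(\rho+u)|\geq1$ and
$\lambda(\rho)\leq\Lambda+2du$. Also $\bar\Delta u\leq(-3\alpha k+C_*)u$, and the second
derivative of $\rho+u$ in the normal direction is at most $C_*u$ in absolute value. So
the mean curvature of this face is at most
\begin{equation}\label{eq:inner}
\Lambda+(2d-3\alpha k+C_*)u<\Lambda.
\end{equation}
By Proposition~\ref{prop:cover}(ii) and \eqref{eq:sandwich}, the other face
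$\mathcal B\cap\{r=r_*\}$ lies in $\bigcup g_w(\Int E)$.

We also have $\{\varrho\leq1-5\sigma\}\subset E^-$. Indeed, let $z$ be such a point and
let $z_0$ be its nearest point in $P_L$. If $r(z_0)\leq r_*$, then $z\in\mathcal B$.
Otherwise $|z_0-p_w|\leq3\sigma$ for some $w$. Then $\rho_w(z)\leq1-\sigma$, and
$z\in g_w(E)$ by (B3).

\smallskip
\noindent\emph{Step 3: rounding the union.}
Here $w$ ranges over the placements, and $i$ ranges over the placements and $0$. Let
\[
W_U=\Bigl\{z\in U:\ \varrho>1-6\sigma,\ \min_ws_w>-\frac\delta4,\
\min_is_i<\frac\delta4\Bigr\}.
\]
Fix smooth cutoffs $\vartheta_1,\vartheta_2$ with values in $[0,1]$. We require
$\vartheta_1=1$ on $(-\infty,\frac12]$, $\vartheta_1=0$ on $[1,\infty)$, $\vartheta_2=0$ on
$(-\infty,-2]$, and $\vartheta_2=1$ on $[-1,\infty)$. On $W_U$ define
\[
F=-\frac1\beta\log\Bigl(\vartheta_1\Bigl(\frac{s_0}\delta\Bigr)e^{-\beta s_0}
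+\vartheta_2\Bigl(\frac{s_0}\delta\Bigr)\sum_w
\vartheta_1\Bigl(\frac{s_w}\delta\Bigr)e^{-\beta s_w}\Bigr).
\]
By Proposition~\ref{prop:cover}(iii), at most $32d^2$ terms are present at each point.

Fix $z\in W_U$. Let $I=\{0\}$ if $s_0(z)\leq-\delta$, and let
$I=\{i:s_i(z)<\delta/2\}$ otherwise. At $z$, each term with index outside $I$, together
with its first two derivatives, is at most $d^Ce^{-\beta\delta/4}$ times the sum of the
terms in $I$. Since $\beta\delta\geq cd^{1/5}$, the functions $F$ and $F_I$ agree at $z$ to
second order, up to an error $O(d^{-10})$. Lemma~\ref{lem:softmin}, \eqref{eq:s0} and
\eqref{eq:s} now give
\begin{equation}\label{eq:F1}
\cD F\geq\frac\Lambda4|\nu-DF|^2-Cd\delta\qquad\text{on }W_U.
\end{equation}
Where $F=0$, we have $s_i\geq-O(d^{-10})$ for $i\in I$, and hence
$\sum\mu_i|s_i|\leq C(\log d)/d$. Therefore
\begin{equation}\label{eq:F2}
\cD F\geq\eta\Lambda-C\log d>0\qquad\text{on }\{F=0\}.
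\end{equation}
Moreover, $DF$ is within $o(1)$ of a convex combination of the vectors $D\varrho$ (if
$0\in I$) and $D\rho_w$ ($w\in I$). We call these vectors \emph{active}. For $w\in I$ we
have $|\rho_w-1|\leq C_*\delta$. Finally, $F=s_w$ on the $w$-th collar, and
$F=\rho-1+\delta$ on $\cC$.

\smallskip
\noindent\emph{Step 4: the new background.}
Let
\[
W'=W_U\cup\bigcup_wg_w\bigl(W\setminus(\cC\cap\{r\leq8\})\bigr).
\]
On the copies we use the old $f$ and $Z$, and the function $\Phi+B$, where $B\geq2$ is
chosen below. It remains to define the data on $W_U$ so that they agree with (A5) of the
old background where $r_w\geq8$. Fix nondecreasing smooth functions $\chi_1,\chi_2$ that
rise from $0$ to $1$ on $[6,7]$ and on $[5,8]$ respectively, with $\chi_2'\geq1/4$ on
$[6,7]$. On the $w$-th collar they are evaluated at $r_w$. Off the collars they are zero.

Set
\[
f=(1-\chi_1)F+\chi_1(\rho_w-1+\delta).
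\]
On the collar, the two functions being interpolated differ by at most $C_*\delta$. So the
cutoff changes $\cD f$ by at most $C_*d\delta$. Thus (A1) follows from
\eqref{eq:distance}, \eqref{eq:F1} and $|f|\leq7\sigma$. Also $Df=D\rho_w+o(1)$ on the
collar.

To define $Z$, fix a smooth function $\zeta$ with $\zeta=0$ on $(-\infty,L]$ and
$|\zeta(r)-(r-L)_+|\leq10^{-4}$. Put $Y=(\zeta(r)x/r,\,y)$. Let $\vartheta_3$ be a cutoff
equal to $0$ below $0.8$ and to $1$ above $0.9$. Let $\vartheta_4$ be a cutoff equal to $1$
below $1.01$ and to $0$ above $1.1$. Using the coordinate expressions $Y_w$ of
\eqref{eq:euclid}, put
\[
Z_U=200Y+10\sum_w\vartheta_3\Bigl(\frac{|\pi_wy|}{|Y|}\Bigr)\vartheta_4(|Y_w|)\,Y_w .
\]
By \eqref{eq:one}, at most one term of the sum is nonzero near each point, and it
contributes a vector of length at most $11$. We claim that $\ip{Z_U}e\geq8.5$ for every
active $e$. This is clear for $e=D\varrho$. For $e=D\rho_w$, \eqref{eq:euclid} gives
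\[
\ip Y{Y_w}\geq|Y|^2-|\pi_wy|^2-10^{-3}.
\]
If $|\pi_wy|\leq0.9|Y|$, then $200\ip Y{Y_w}\geq30$, which dominates the sum. Otherwise the
sum contributes exactly $10Y_w$, and $\ip{Z_U}{Y_w}\geq9$. This proves the claim. Now set
\[
Z=(1-\chi_1)Z_U+200\chi_1\rho_wD\rho_w.
\]
Then $\ip Z{Df}\geq8$. The field $Z$ is built from orthogonal projections and fixed
functions of one variable, and $0.8\leq|Y|\leq12$. Hence the bounds in (A2) hold with a
constant $C_0$ independent of $\sigma$, $\alpha$ and $d$. This fixes $C_0$.

Finally, set
\[
\Phi=(1-\chi_1)\Phi_\circ+\chi_1\,\Phi_\circ\circ g_w^{-1}+B\chi_2.
\]
Consider the quantity $\bar\Delta\Phi-\Lambda\ip e{D\Phi}$ for an active $e$. By
Lemma~\ref{lem:Phi}, the first two terms contribute at least $2d$, apart from an error
caused by the derivatives of $\chi_1$. This error is supported in $\{6\leq r_w\leq7\}$, and
it is at most $C_*d$ with $C_*$ independent of $B$. On the collar we have $e=D\rho_w$, which
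is orthogonal to $Dr_w$. So the last term contributes
$B\bar\Delta\chi_2\geq B(ck\chi_2'-C)$. Choosing $B=B(\alpha)$ large, we get
\[
\bar\Delta\Phi-\Lambda\ip{Df}{D\Phi}\geq2d-o(d).
\]
Since $|D\Phi|$ and $\|D^2\Phi\|$ are at most $C_*$ on $W_U$, (A3) holds with a constant
$C_1=C_1(\alpha)$. Conditions (A4) and (A5) are immediate. None of these constants depends
on the old stage.

\smallskip
\noindent\emph{Step 5: the outer barrier.}
Define $\widehat E\subset N'$ to be $g_w(E^+)$ on the attached copies, and
\[
\widehat E\cap U=\{\varrho\leq1-6\sigma\}\cup\{\min_ws_w\leq-\delta/4\}
\cup\{z\in W_U:F\leq0\}.
\]
The two definitions agree on the collars. By Lemma~\ref{lem:softmin}, $F<0$ near the
boundary of $W_U$ given by its first two defining inequalities, and $F>0$ near the boundary
given by the third. Also $\ip Z{DF}\geq7.5$ on $W_U$. Hence $\widehat E$ is a compact
smooth domain, and $\partial\widehat E\cap U=\{F=0\}$.

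On this part of the boundary, $H>\Lambda$ by \eqref{eq:F2}, and $\ip Z\nu\geq7$. On the
remaining part, $H=h^+\geq h$ and (B1) holds by Corollary~\ref{cor:plus}. So
$\partial\widehat E$ satisfies $H\geq h$ and (B1) everywhere. By construction,
$g_w(E)\subset\widehat E$ and $\mathcal B\subset\Int\widehat E$.

We check the conclusion of (B2) at every point $z'$ of the compact set
$\widehat E\setminus\Int E^-$. Suppose first that $z'\in U$, and that $r_w\leq8.5$ if $z'$
lies in the $w$-th collar. By Step~2, \eqref{eq:sandwich} and Lemma~\ref{lem:softmin}, at $z'$
\[
\varrho\geq1-5\sigma,\qquad \min_ws_w\geq-C_*\eta,\qquad \min_is_i\leq C(\log d)/d.
\]
So the closed $\delta/20$-ball about $z'$ lies in $W_U$. In the remaining case, $z'$ lies in a
copy of $E^+\setminus\Int E$. It is then within $C_*\eta e^{-\Phi(z)}$ of a point $z$ of the
copy of $M$, where $\Phi$ is the old function. Since $B\geq2$, the ball required at $z'$ has
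radius at most $\frac\delta{40}e^{-\Phi(z)}$. Hence it lies in the ball given by (B2) at $z$.

\smallskip
\noindent\emph{Step 6: the flow.}
Flow $\partial\widehat E$ with $\tilde h=h$. The inequality $H\geq h$ is preserved, so the
domains $\widehat E_t$ decrease. Each $g_w(M)$ is stationary, so
$g_w(E)\subset\widehat E_t$ by the avoidance principle. A first contact of
$\partial\widehat E_t$ with $\mathcal B$ could therefore occur only on the lateral face. There
\eqref{eq:inner} would contradict $H\geq\Lambda$. Thus $\partial\widehat E_t$ stays in the
compact subset $\widehat E\setminus\Int E^-$ of $W'$.

By Proposition~\ref{prop:flow}, the flow converges to the boundary of a domain $E'$ with
$H=h$ and (B1). Step~5 gives (B2). The inclusions
$\mathcal B\subset E'\subset\widehat E$ give (B3).
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\begin{theorem}\label{thm:general}
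There are absolute constants $\kappa_0>0$ and $n_0$ such that the following holds for
$n\geq n_0$ and $|\kappa|\leq\kappa_0$. There is a complete, connected, noncompact, two-sided
immersion $M^n\to\MM$ with constant mean curvature $\Lambda$ and bounded second fundamental
form, which satisfies \eqref{eq:gap} with $H=\Lambda$.
\end{theorem}

\begin{proof}
We first give an initial stage. If $\kappa>0$, then $P$ is compact, and we take
$N=\{\rho<2\}$. If $\kappa\leq0$, choose a closed quotient $P/\Gamma$ in which the ball of
radius $20$ about $o$ embeds. For $\kappa<0$ such a quotient exists by the residual finiteness
of cocompact lattices. Let $\Gamma$ act trivially on $y$, and take $N=\{\rho<2\}/\Gamma$. Put
\[
E=\{\rho\leq1\},\quad W=\{|\rho-1|<\delta\},\quad f=\rho-1+\delta,\quad Z=200\rho D\rho.
\]
Let $\chi$ be a cutoff that vanishes for $r\leq12$ and equals $1$ outside $\{r<13\}$. Let
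$\Phi$ equal $\Phi_\circ$ for $r\leq13$, and cut it off to zero on $13\leq r\leq14$. Set
\[
h=\Lambda-200K_3d\,\chi\,(\rho-1).
\]
By \eqref{eq:distance} and Lemma~\ref{lem:Phi}, this is a stage, provided that $C_0$ and $C_1$
were chosen large enough. By Proposition~\ref{prop:step}, there is a stage of depth at least $T$
for every $T$.

Choose a point of its boundary in the core. Lift the boundary to the universal cover of $N$,
take the component through a lift of that point, and compose with the developing map into $\MM$.
This gives a complete, pointed, two-sided immersion $M_T\to\MM$. By
Proposition~\ref{prop:flow}, applied to the stationary flow, $|A|\leq C(d)$ on $M_T$. On the
intrinsic ball of radius $T$ we have $H=\Lambda$, and \eqref{eq:psi} reads
\[
-\Delta\psi-q\psi\geq2d\,\psi,\qquad \psi>0.
\]
Multiplying by $\phi^2/\psi$ and integrating by parts, as in \cite{FCS}, we obtain
\[
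\int\bigl(|\nabla\phi|^2-q\phi^2\bigr)\geq2d\int\phi^2\geq\frac{\Lambda^2}n\int\phi^2
\]
for all $\phi$ supported in this ball.

The curvature bound gives local graphs of uniform size, and Schauder estimates bound all their
derivatives. After ambient isometries, a subsequence therefore converges smoothly, in the pointed
intrinsic sense, to a complete, connected, two-sided immersion with $H=\Lambda$ and
$|A|\leq C(d)$. The last inequality passes to the limit. The limit is noncompact, because
$q\geq\Lambda^2/n+n\kappa>0$ and so $\phi=1$ would violate the inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sphere}]
Apply Theorem~\ref{thm:general} with $0<\kappa\leq\kappa_0$ and rescale to the unit sphere.
Inequality \eqref{eq:gap} is scale invariant, and the mean curvature becomes
$\Lambda/\sqrt\kappa$. This is continuous in $\kappa$ and tends to infinity as $\kappa\to0$. At
$\kappa=\kappa_0$ it is at most $H_0n$, where $H_0=2/\sqrt{\kappa_0}$. Hence it takes every value
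$H\geq H_0n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyperbolic}]
For $H\geq H_0n$, argue as above with $\kappa<0$. For $0\leq H\leq n$, there is a complete
noncompact umbilic hypersurface of mean curvature $H$, and it has $q=H^2/n-n\leq0$.

For $n<H<H_0n$ we use tubes, as in \cite{Wang}. Let $j=\lceil n/2\rceil$. The tube of radius $R$
around a totally geodesic $\mathbb H^j$ has
\[
H=(n-j)\coth R+j\tanh R,\qquad q=\frac{n-j}{\sinh^2R}-\frac j{\cosh^2R}.
\]
The bottom of the spectrum of its Laplacian is $(j-1)^2/(4\cosh^2R)$. We have $H\geq H_0n$ when
$\tanh R=1/(4H_0)$, and $H\to n$ as $R\to\infty$. So every value in $(n,H_0n)$ is attained with
$\tanh R\geq1/(4H_0)$. For such $R$ we have $q\leq16H_0^2n/\cosh^2R$. Since $H_0$ is independent of
$n$, this is less than the bottom of the spectrum when $n$ is large. Thus \eqref{eq:stable} holds.
\end{proof}

\begin{thebibliography}{99}

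\bibitem{BCE}
J.~L. Barbosa, M.~do Carmo, and J.~Eschenburg, \emph{Stability of hypersurfaces of constant mean
curvature in Riemannian manifolds}, Math. Z. \textbf{197} (1988), 123--138.

\bibitem{CMR}
G.~Catino, P.~Mastrolia, and A.~Roncoroni, \emph{Two rigidity results for stable minimal
hypersurfaces}, Geom. Funct. Anal. \textbf{34} (2024), 1--18.

\bibitem{CHL}
J.~Chen, H.~Hong, and H.~Li, \emph{Do Carmo's problem for CMC hypersurfaces in $\R^6$},
arXiv:2503.08107.

\bibitem{Cheng}
X.~Cheng, \emph{On constant mean curvature hypersurfaces with finite index}, Arch. Math.
\textbf{86} (2006), 365--374.

\bibitem{CLS}
O.~Chodosh, C.~Li, and D.~Stryker, \emph{Complete stable minimal hypersurfaces in positively
curved 4-manifolds}, J. Eur. Math. Soc. \textbf{28} (2026), 1457--1487.

\bibitem{Sil}
A.~M. da Silveira, \emph{Stability of complete noncompact surfaces with constant mean curvature},
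Math. Ann. \textbf{277} (1987), 629--638.

\bibitem{dC}
M.~do Carmo, \emph{Hypersurfaces of constant mean curvature}, Differential Geometry
(Pe\~n\'iscola, 1988), Lecture Notes in Math. 1410, Springer, 1989, 128--144.

\bibitem{EH}
K.~Ecker and G.~Huisken, \emph{Interior estimates for hypersurfaces moving by mean curvature},
Invent. Math. \textbf{105} (1991), 547--569.

\bibitem{ENR}
M.~F. Elbert, B.~Nelli, and H.~Rosenberg, \emph{Stable constant mean curvature hypersurfaces},
Proc. Amer. Math. Soc. \textbf{135} (2007), 3359--3366.

\bibitem{FCS}
D.~Fischer-Colbrie and R.~Schoen, \emph{The structure of complete stable minimal surfaces in
3-manifolds of non-negative scalar curvature}, Comm. Pure Appl. Math. \textbf{33} (1980),
199--211.

\bibitem{GMM}
F.~Gaia, R.~Mazzeo, and I.~Miranda, \emph{Stable constant mean curvature hypersurfaces in
$\mathbb H^n$}, arXiv:2609.34283.

\bibitem{HLW}
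H.~Hong, H.~Li, and G.~Wang, \emph{The stable Bernstein theorem in $\R^7$}, arXiv:2609.15720.

\bibitem{HW}
H.~Hong and G.~Wang, \emph{Stable minimal hypersurfaces in positively curved $4$-manifolds},
arXiv:2608.22261.

\bibitem{INS}
S.~Ilias, B.~Nelli, and M.~Soret, \emph{On the entropies of hypersurfaces with bounded mean
curvature}, arXiv:1308.0628.

\bibitem{Mir}
I.~Miranda, \emph{Finite index constant mean curvature hypersurfaces in low dimensions},
arXiv:2604.06141.

\bibitem{MRR}
R.~Monneau, J.-M. Roquejoffre, and V.~Roussier-Michon, \emph{Travelling graphs for the forced mean
curvature motion in an arbitrary space dimension}, arXiv:1107.0896.

\bibitem{Niu}
G.~Niu, \emph{On do Carmo's question: the properly embedded case}, arXiv:2611.08454.

\bibitem{Rogers}
C.~A. Rogers, \emph{A note on coverings}, Mathematika \textbf{4} (1957), 1--6.

\bibitem{Simons}
J.~Simons, \emph{Minimal varieties in Riemannian manifolds}, Ann. of Math. \textbf{88} (1968),
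62--105.

\bibitem{Ver}
R.~Vershynin, \emph{High-Dimensional Probability}, Cambridge University Press, 2018.

\bibitem{Wang}
Z.~Wang, \emph{Finite index constant mean curvature hypersurfaces in space forms of dimension at
most seven}, arXiv:2609.19120.

\end{thebibliography}

\end{document}
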